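\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath,hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ra}{\rightarrow}
\newcommand{\La}{\Lambda}
\newcommand{\rb}{\bar{\rho}}
\newcommand{\dd}{\mathfrak{d}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\gr}{gr}

\title[Lubin-Tate theory and the $p$-adic Langlands correspondence]{On non-abelian Lubin-Tate theory and the $p$-adic Langlands correspondence for $\GL_2(F)$}
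\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a finite extension of $\mb{Q}_p$, with $p$ odd. We prove that the Lubin-Tate tower at infinity gives a bijection between the absolutely irreducible two-dimensional mod $p$ Galois representations of $F$ and those supersingular representations of $\GL_2(F)$ which have non-abelian cohomology and Gelfand-Kirillov dimension at most $[F:\mb{Q}_p]$. The bijection extends to all deformations. This gives a $p$-adic local Langlands correspondence for $\GL_2(F)$ in the residually irreducible case. The proof that a representation is determined by its Galois parameter is purely local.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent The $p$-adic local Langlands correspondence for $\GL_2(\mb{Q}_p)$ (\cite{col}, \cite{cdp}) rests on a theorem of Breuil \cite{br}: supersingular representations are in bijection with irreducible two-dimensional mod $p$ Galois representations. For an extension $F$ of degree $d>1$ this fails, as there are far too many supersingular representations (\cite{bp}). It has been an open problem to say which of them belong to the correspondence, and to classify these.

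\medskip

\noindent Chojecki \cite{cho} studied the correspondence for $\GL_2(\mb{Q}_p)$ in the cohomology of the Lubin-Tate tower at infinity. He asked whether one can reconstruct it from the completed or the analytic cohomology of the tower, and thereby reach other groups and all local Galois representations. We answer this for $\GL_2(F)$ in the residually irreducible case.

\medskip

\noindent Throughout, $p>2$ and $E$ is a finite extension of $\mb{Q}_p$ with integers $\mc{O}$, uniformiser $\varpi$ and residue field $k$. Let $G=\GL_2(F)$, let $D$ be the quaternion division algebra over $F$, and let $G_F$ be the absolute Galois group. The tower is a $G$-torsor over $\mb{P}^1$, so an admissible smooth representation $\pi$ gives a sheaf $\mc{F}_\pi$ on $\mb{P}^1$. Scholze \cite{sch} proved that
$$\mc{S}^i(\pi)=H^i_{et}(\mb{P}^1_{\mb{C}_p},\mc{F}_\pi)$$
is an admissible representation of $D^\times$ with a continuous action of $G_F$. We call $\pi$ \emph{non-abelian} if $\mc{S}^1(\pi)\otimes\bar{k}$ has an irreducible Galois subquotient of dimension greater than one. We write $\dim\pi$ for the Gelfand-Kirillov dimension. We have two goals. The first is a classification.

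\begin{theoA}
Let $\pi$ be an absolutely irreducible admissible $k$-representation of $G$ which is non-abelian and has $\dim\pi\leq d$. Then $\pi$ is supersingular and $\mc{S}^1(\pi)=\rb_\pi\otimes\tau$, where $\rb_\pi:G_F\ra\GL_2(k)$ is absolutely irreducible and $\tau$ is a representation of $D^\times$. The map $\pi\mapsto\rb_\pi$ is a bijection from isomorphism classes of such $\pi$ onto isomorphism classes of absolutely irreducible $\rb:G_F\ra\GL_2(k)$.
\end{theoA}

\noindent We write $\pi(\rb)$ for the inverse. The second goal is to lift it to characteristic zero. A central character $\zeta$ determines a Galois character $\delta$ (see Section 2.1).

\begin{theoB}
Let $\zeta:F^\times\ra\mc{O}^\times$ lift the central character of $\pi(\rb)$, and let $\rho^{univ}$ be the universal deformation of $\rb$ with determinant $\delta$, over the ring $R$. The smooth $\mc{O}[G]$-modules of finite length with central character $\zeta$ and all constituents $\pi(\rb)$ form a category equivalent to that of $R$-modules of finite length. On it, $\mc{S}^1$ is of the form $\rho^{univ}\otimes_R(-)$.

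In particular, $\mc{S}^1$ gives a bijection $B(\rho)\leftrightarrow\rho$ between unitary Banach $E$-representations of $G$ with an invariant unit ball reducing to $\pi(\rb)$ and deformations $\rho:G_F\ra\GL_2(\mc{O})$ of $\rb$.
\end{theoB}

\noindent There is no condition on the ramification of $F$ and no genericity condition on $\rb$. We also obtain local-global compatibility for definite quaternion algebras (Theorem 4.8).

\medskip

\noindent For $F=\mb{Q}_p$, Scholze's functor has been studied by means of the known correspondence (\cite{ck}, \cite{hw}, \cite{dps2}). For $F\neq\mb{Q}_p$ the main earlier results concern representations of global origin, with $F$ unramified and $\rb$ generic. Breuil, Herzig, Hu, Morra and Schraen computed their dimension \cite{b1} and their multivariable $(\varphi,\mc{O}_F^\times)$-modules \cite{b2}. Whether these representations depend only on $\rb$ is the main question left open in \cite{b3}. Sorgdrager \cite{sor} proved that Banach representations with an infinitesimal character have dimension at most $d$ (see also \cite{zh}), which makes our hypothesis natural. Theorem A assumes no global origin.

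\medskip

\noindent We view $\mc{S}^1$ as a Hecke operator on the stack of bundles on the Fargues-Fontaine curve, as in \cite{fs} and \cite{hm}. Comparing two legs, in the manner of Drinfeld and V.~Lafforgue, we show that $\rb\otimes\pi$ is the quotient of the compactly supported analytic cohomology of the Drinfeld half-plane, with coefficients in $\tau$, by an induced representation. This is a local counterpart of the removal of the ordinary locus in \cite{cho}, and it gives a Hecke eigenproperty. Then we follow Drinfeld \cite{dr}: the eigenproperty forces the Whittaker coefficient of $\pi$ to be the $d$-th symmetric power of $\rb$. This symmetric power already appears in \cite{b2} and \cite{b3}. Global methods enter only in Section 4.4, for existence.

\section{The Lubin-Tate tower at infinity}

In this section we set up Hecke operators and Whittaker coefficients. Let $\mb{F}_q$ be the residue field of $F$ and $\varpi_F$ a uniformiser. Let $B$ be the upper triangular Borel subgroup, $N\simeq F$ its unipotent radical, $\bar{N}$ the opposite one, and $P=\left(\begin{smallmatrix}*&*\\0&1\end{smallmatrix}\right)$.

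\subsection{Sheaves and Hecke operators}

We fix $s\geq1$ and a complete algebraically closed field $C\supset E$, which we enlarge when needed. All v-stacks are over $\Spd C$. We put $\La=\mc{O}^+/\varpi^s$, and all $\La$-modules are understood in the almost sense. We use Mann's six functors for $\La$-modules \cite{man}, extended to stacks in \cite{hm} and \cite{hem}.

An object is \emph{discrete} if its pullback to each strictly totally disconnected $S$ is an ordinary complex of $\La(S)$-modules. Its cohomology groups are those of these complexes. Discrete objects embed fully faithfully in complexes of v-sheaves. They are preserved by pullbacks and by the $!$-pushforwards along the partially proper maps below. The vanishing of a discrete object, or of a cohomology class, can be tested at geometric points. On $[S/G]$ they are complexes of smooth representations. We often write $\pi$ for $\pi\otimes_{\mc{O}}\La$.

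\medskip

Let $\Bun$ be the stack of rank two bundles on the Fargues-Fontaine curve of $F$, and $\Div^m$ the space of effective divisors of degree $m$ (\cite{fs}). A representation $V$ of the Weil group $W_F$ is a local system on $\Div^1$, and $V_x$ denotes its pullback along a leg $x:S\ra\Div^1$. Our sheaves on $\Bun$ are periodic under tensoring with $\mc{O}(1)$, and morphisms are computed on one component. Let $j$ be the inclusion of the semistable locus, which is $[*/G]$ in even degree and $[*/D^\times]$ in odd degree. Let $i$ be its complement, and let $b$ be the point $\mc{O}\oplus\mc{O}(1)$. Put
$$(T_x\mc{A})(\mc{E})=R\Gamma(\{\mc{E}'\subset\mc{E}\},\mc{A})[1],\qquad (Z_x\mc{A})(\mc{E})=\mc{A}(\mc{E}(-x))(-1),$$
where $\mc{E}/\mc{E}'$ has length one at $x$. Both projections of the Hecke correspondence are $\mb{P}^1$-bundles. By Poincar\'e duality (\cite[\S3.10]{man}), $Z_x^{-1}T_x$ is left and right adjoint to $T_x$. On sheaves with central character $\zeta$, the functor $Z_x$ is the twist by a character $\delta$ of $W_F$. Up to a Tate twist, $\delta$ corresponds to $\zeta$ by class field theory.

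\medskip

The modifications of $\mc{O}^2$ are stable over the Drinfeld half-plane $\Omega$ and of type $b$ over $\mb{P}^1(F)$. Hence, for a representation $\tau$ of $D^\times$,
\begin{equation}
j^*T_xj_!\tau=R\Gamma_c(\Omega,\tau)[1],\qquad j^*T_xi_*\mc{B}=\Ind_B^G(\mc{B}_b)[1].\tag{2.1}
\end{equation}
Here $B$ acts through its embedding in $\mathrm{Aut}(b)=(F^\times)^2\ltimes H^0(\mc{O}(1))$, which sends $N$ to the sections vanishing at $x$. All modifications of $\mc{O}(1/2)$ are trivial, and so are all modifications of $b$ but one. Hence, for a representation $Y$ of $G$,
\begin{equation}
j^*T_xj_!Y=j^*T_xj_*Y=R\Gamma(\mb{P}^1,Y)[1],\qquad (T_xj_!Y)_b=R\Gamma_c(\mb{A}^1,Y)[1].\tag{2.2}
\end{equation}
The torsor over $\mb{P}^1$ is the Lubin-Tate tower. The one over $\mb{A}^1$ comes from the $N$-torsor $H^0(\mc{O}(x))\ra H^0(\mc{O}(x)/\mc{O})=\mb{A}^1$. Both complexes $R\Gamma_c$ lie in degrees $1$ and $2$, since $H^0_c$ vanishes by the maximum principle.

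For admissible $\pi$, Theorem 3.2 of \cite{sch} gives $H^i(\mb{P}^1,\pi\otimes\La)=\mc{S}^i(\pi)_x\otimes\La$. (By d\'evissage this does not depend on the untilt used to define $\La$.) By \cite[Proposition 4.7]{sch}, $\mc{S}^0(\pi)$ vanishes exactly when $\pi^{\SL_2(F)}=0$, and the norm one group $D^1$ acts trivially on it.

\begin{lemm}
There is a functor $T_{x+y}$, depending only on the divisor $x+y$, and a triangle
$$T_{x+y}\ra T_xT_y\ra\La_\Delta\otimes Z_x,$$
where $\Delta$ is the closed locus $x=y$. Over $\Delta$ the second map is the counit of the adjunction, and it has a section.
\end{lemm}
\begin{proof}
Define $T_{x+y}$ by the pairs $\mc{E}_0\subset\mc{E}_2$ whose determinant has divisor $x+y$, with the shift $[2]$. The map forgetting $\mc{E}_1$ in a chain $\mc{E}_0\subset\mc{E}_1\subset\mc{E}_2$ is proper. It is an isomorphism except where $x=y$ and $\mc{E}_0=\mc{E}_2(-x)$, and there its fibre is $\mb{P}^1$. This gives the triangle, whose second map is the trace along this $\mb{P}^1$.

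Over $\Delta$, the natural map of line bundles $(\mc{E}_2/\mc{E}_1)(-x)\ra\mc{E}_1/\mc{E}_0$ vanishes exactly on the exceptional locus. Its Kummer class with supports gives a map $Z_x\ra T_xT_x$. The composite with the trace is the degree on the exceptional line, which is $-2$, hence a unit.
\end{proof}

\subsection{Whittaker coefficients}

Here $s=1$, so $\La$ is a quotient of $\mc{O}^{\flat+}$. The space $\widehat{N}$ of continuous characters $N\ra1+\mc{O}^{\flat\circ\circ}$ is a perfectoid open polydisc. Its coordinates are $t_l=\psi(n_l)-1$, for a $\mb{Z}_p$-basis $n_1,\dots,n_d$ of a lattice $N_0$. We have $\widehat{N}=H^0(\omega)$, where $\omega\simeq\mc{O}(d)$ is the pullback of $\mc{O}(1)$ from the curve of $\mb{Q}_p$. Thus $(\widehat{N}\setminus0)/F^\times=\Div^d$.

For a smooth representation $Y$ of $N$ let $\mc{W}(Y)$ be the complex on $\widehat{N}$ with fibres
$$R\Gamma_c([*/N],Y\otimes\psi)=\varinjlim_{N_0}R\Gamma(N_0,Y\otimes\psi),$$
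the limit being taken along corestrictions. Compare the $\ell$-adic transform of \cite{alb}.

\begin{lemm}
The functor $\mc{W}$ is an equivalence on discrete objects, with inverse $R\Gamma_c(\widehat{N},-\otimes\psi^{-1})[d]$. Both functors are compatible with the action of $P/N$, up to a twist by a fixed character.
\end{lemm}
\begin{proof}
By base change and the projection formula it is enough to integrate the kernel $\psi$ in each variable. The group $H^*(N_0,\psi)$ is killed by $\psi(n)-1$ for all $n\in N_0$. If $\psi\neq1$, these elements have arbitrarily small valuation as $N_0$ grows. So the integral over $[*/N]$ is the skyscraper sheaf at the origin, in degree $d$.

On the other side, $R\Gamma_c(\widehat{N},\La)[d]$ is free on the monomials $t^{-a}$ with $a\in\mb{Z}[1/p]_{>0}^d$. This is the local cohomology of the group ring $\La[N]$ along $(t_1,\dots,t_d)$. It equals $\La[N]\otimes_{\La[N_0]}C(N_0,\La)=C_c(N,\La)$, the unit for convolution on $[*/N]$.
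\end{proof}

Taking the trace to the curve of $\mb{Q}_p$, we see that an $\omega$-torsor on the curve gives a torsor under $1+\mc{O}^{\flat\circ\circ}$. Hence it gives an invertible $\La$-module $\mc{L}$.

\begin{lemm}
For the tautological $\omega$-torsor over $\mb{A}^1=H^0(\omega(x)/\omega)$ we have $R\Gamma_c(\mb{A}^1,\mc{L})=0$.
\end{lemm}
\begin{proof}
The curve of $F$ is finite \'etale over that of $\mb{Q}_p$, so we may assume $F=\mb{Q}_p$. Choose $\chi\in\widehat{N}$ with divisor $x$, and $\psi\in\widehat{N}$ not vanishing at $x$. Multiplication by $\psi$ identifies our line with $H^0(\mc{O}(x)/\mc{O})=\widehat{N}/\chi^{\mb{Q}_p}$, and $\mc{L}$ with the local system given by the character $\psi$ of $\mb{Q}_p$. The group $\chi^{\mb{Q}_p}$ acts on $R\Gamma_c(\widehat{N},\La)[1]=C_c(N,\La)$ through the character $\chi^{\pm n}$ at the point $n$. As $\psi\chi^{\pm n}$ is never trivial, the preceding proof gives the vanishing.
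\end{proof}

For $\dd\in\Div^m$ let $\Bun_N(\dd)$ be the stack of extensions $0\ra\omega(-\dd)\ra\mc{E}\ra\mc{O}\ra0$. It carries the sheaf $\mc{L}$. We put
$$\mc{W}(\mc{A})(\dd)=R\Gamma_c(\Bun_N(\dd),\mc{A}\otimes\mc{L})[m-d].$$
This is defined, since $\Bun_N(\dd)$ is a Banach-Colmez space for $m>d$, and has a cohomologically smooth cover by $[*/N]$ for $m\leq d$. For $m=d$ it is $[*/N]$, and we recover $\mc{W}(j^*\mc{A})$. The next result is an analogue of the geometric Casselman-Shalika formula (\cite{dr}, \cite{fgv}).

\begin{prop}
On $\Div^m\times\Div^1$ there is a triangle
$$\mc{W}(\mc{A})(\dd+x)\ra\mc{W}(T_x\mc{A})(\dd)\ra\mc{W}(Z_x\mc{A})(\dd-x),$$
whose last term is extended by zero from the closed locus $x\leq\dd$.
\end{prop}
\begin{proof}
The pairs $\mc{E}'\subset\mc{E}$ with $\omega(-\dd)\not\subset\mc{E}'$ form an open substack isomorphic to $\Bun_N(\dd+x)$, compatibly with $\mc{L}$. On the complement, $\mc{E}'(x)$ is the pushout of $\mc{E}$ along $\omega(-\dd)\ra\omega(x-\dd)$. The fibres of $\mc{E}\mapsto\mc{E}'(x)$ are torsors under the line $H^0(\omega(x-\dd)/\omega(-\dd))$. If $x\not\leq\dd$, the integral of $\mc{L}$ along them vanishes by Lemma 2.3. If $x\leq\dd$, then $\mc{L}$ descends, and the integral contributes $(-1)[-2]$.
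\end{proof}

For a $C$-point $x$ let $\widehat{N}_x\subset\widehat{N}$ be the space of sections vanishing at $x$. Define $I_xY\ra Y$ by letting $\mc{W}(I_xY)$ be the extension by zero of $\mc{W}(Y)$ from the complement of $\widehat{N}_x$.

\begin{lemm}
The cone of $I_xY\ra Y$ is $R\Gamma_c(\mb{A}^1,Y)(1)[2]$. The functor $I_x$ is exact on smooth representations.
\end{lemm}
\begin{proof}
The functor $Y\mapsto R\Gamma_c(\mb{A}^1,Y)$ is a convolution on $[*/N]$. Under $\mc{W}$ it becomes multiplication by $R\Gamma_c(\mb{A}^1,\psi)$, which is $\La_{\widehat{N}_x}(-1)[-2]$ by Lemma 2.3. This proves the first claim and shows that $I_x$ has amplitude $[0,1]$. So $H^1I_x$ is right exact, and it is enough to show that it kills $Y=\La[N/N_0]$. In this case $\mc{W}(Y)$ is the Koszul complex of $t_1,\dots,t_d$, in degrees $0,\dots,d$.

For $r\in C^\flat$ let $A_r$ be the ring $\La(\{|t_l|\leq|r|\})$. In the untilt at $x$, the subspace $\widehat{N}_x$ is the zero locus of a linear combination of the functions $\log\psi(n_l)^\sharp$. By \cite[Remark 7.5]{bs}, the restriction from $A_r$ to this locus is almost surjective. Let $J_r$ be its kernel. The compactly supported cohomology of the open polydisc of radius $|r|$ is $H_r[-d]$, where $H_r$ is free on the $(t/r)^{-a}$. Therefore $I_xY$ is the colimit, as $|r|\ra1$, of the Koszul complexes of the $t_l$ on $H_r\otimes^L_{A_r}J_r$.

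The Koszul complex of the $t_l/r$ on $H_r$ lies in degree $0$. It is related to that of the $t_l$ by maps in both directions whose composites are $r^d$. So the positive cohomology at level $r$ is killed by $r^d$, and the colimit is almost zero.
\end{proof}

\subsection{Sheaves on $\Div^1$}

Counting monomials on the punctured disc gives
\begin{equation}
R\Gamma_c(\Spd L\times_\kappa\Spd C,\mc{O}^+/\varpi)=(L/\mf{m}_L)\otimes_\kappa\mc{O}_C/\varpi\,[-1]\tag{2.3}
\end{equation}
for $L=\kappa((t^{1/p^\infty}))$ and $\kappa=\mb{F}_q$ or $\bar{\mb{F}}_q$. Passing to the limit, we get the same formula for $L=\mb{C}_p^\flat$.

\begin{lemm}
Let $M$ be an $\mc{O}_C/\varpi^s$-module with a linear action of a finite quotient of $G_F$. Then $R\Gamma(\Div^1,M)=R\Gamma(G_F,M)$. If $U$ is the complement of finitely many $C$-points, then $H^0(U,M)=M^{G_F}$.
\end{lemm}
\begin{proof}
The space $\Div^1$ has the $G_F$-cover $(\Spd\mb{C}_p^\flat\times_{\mb{F}_q}\Spd C)/\varphi$. On $\mb{C}_p^\flat/\mf{m}$ the map $\varphi-1$ is surjective with kernel $\mb{F}_q$. So the first claim follows from (2.3) and d\'evissage.

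For the second we show that the local cohomology at a point vanishes in degrees $0$ and $1$. This is \'etale local and stable under extensions, so we may assume that $s=1$, $F=\mb{Q}_p$ and $M$ is constant. Under $\mc{W}^{-1}$ the skyscraper sheaf becomes $C_c(\mb{Q}_p^\times,\La)[1]$, and $M$ becomes $C_c(N,M)$. We must see that a $P$-equivariant map $C_c(\mb{Q}_p^\times,\La)\ra C_c(N,M)$ is zero. Evaluation at the origin turns it into an $M$-valued measure invariant under $1+p\mb{Z}_p$. Such a measure vanishes, because $pM=0$.
\end{proof}

Applying the lemma in one variable at a time, we get the same description of $H^0$ on the space $U^{[m]}\subset U^m$ of tuples of distinct points.

\begin{lemm}
Let $s=1$, let $V$ be an absolutely irreducible two-dimensional $k$-representation of $G_F$, and let $\sigma:U^d\ra\Div^d$ be the sum. For a $\La$-module $M$ put $\mc{K}_M=\sigma_!(V^{\boxtimes d}\otimes M)$, viewed on $\widehat{N}$ and extended by zero. Then $\mc{W}^{-1}(\mc{K}_M)$ lies in degrees $\geq0$.
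\end{lemm}
\begin{proof}
Let $U'$ be the preimage of $U$ in $H^0(\mc{O}(1))\setminus0$. Let $\mb{D}\supset\mb{D}^{++}$ be the invariants of $\Gal(\bar{F}/F^{ab})$ in $V\otimes_k\mb{C}_p^\flat$ and in $V\otimes_k\mf{m}$. By (2.3) and almost purity, $R\Gamma_c(U',V)=H[-1]$, where $H$ is an extension of $(\mb{D}/\mb{D}^{++})\otimes\La$ by copies of $C_c(F^\times,V\otimes\La)$.

As $V$ has no vector fixed by $\Gal(\bar{F}/F^{ab})$, the non-zero classes of $\mb{D}/\mb{D}^{++}$ have negative valuation. The element $\varpi_F$ multiplies valuations by $q^{\pm1}$. Hence $H$ is flat over the group ring $\La[\varpi_F^{\mb{Z}}]$. Now $\mc{W}^{-1}(\mc{K}_M)$ is obtained from $H^{\otimes d}\otimes M$ by pushing forward along the classifying stack of $\ker((F^\times)^d\ra F^\times)$. This means taking the homology of $\mb{Z}^{d-1}$, which lies in degree $0$ by flatness, and then the cohomology of a compact group.
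\end{proof}

\section{On admissible representations}

We now turn to representations of $G$. We first record how $\mc{S}^i$ behaves on irreducible ones, and then draw the only consequence of the bound $\dim\pi\leq d$ which we need. Supersingular representations are always assumed to be admissible and absolutely irreducible.

\subsection{General facts}

\begin{theo}[Pa\v{s}k\=unas \cite{pas}]
Let $\pi$ be supersingular. Then $\pi|_P$ is absolutely irreducible, and $\Hom_P(\pi,\pi')=\Hom_G(\pi,\pi')$ for every smooth $k$-representation $\pi'$ with the same central character.
\end{theo}

In particular, every $P$-stable submodule of $\pi\otimes_kM$ has the form $\pi\otimes M'$.

\begin{lemm}
If $\pi$ is a character, a principal series or a twist of the Steinberg representation, then the irreducible Galois subquotients of $\mc{S}^1(\pi)$ are characters. In the last two cases $D^1$ acts non-trivially on $\mc{S}^1(\pi)$.
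\end{lemm}
\begin{proof}
For a character we get twists of the cohomology of $\mb{P}^1$, so it is enough to treat $\Ind_B^G(\chi_1\otimes\chi_2)$. We integrate over the chains $\mc{M}\subset\mc{E}'\subset\mc{E}=\mc{O}(1/2)$, with $\mc{M}$ a line bundle of degree $0$. Such a chain is determined by $\mc{M}\subset\mc{E}$. So the space is $(H^0(\mc{E})\setminus0)/F^\times$, independently of $x$, and the local system depends on $x$ only through $\chi_2$. By Lemma 2.6, $G_F$ acts by a character.

Choose a coordinate $t$ on the disc $H^0(\mc{E})$ on which $\mu_{q^2-1}$ acts linearly and $\varpi_F$ acts by $t\mapsto t^{q^2}$. By (2.3), the part of the cohomology of $(H^0(\mc{E})\setminus0)/\varpi_F^{\mb{Z}}$ on which $\mu_{q+1}\subset D^1$ acts non-trivially lies in degree $1$. It contains the non-zero classes $t^{-a}$ for $1\leq a\leq q-1$. These are fixed by $1+\varpi_F\mc{O}_F$ and realise all characters of $\mu_{q-1}$. One of them therefore gives a class in $\mc{S}^1(\pi)\otimes\La$.
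\end{proof}

\begin{lemm}
If $\pi$ has finite length and supersingular constituents, then $(T_xj_!\pi)_b$ lies in degrees $\leq0$, and $\mc{S}^0(\pi)=\mc{S}^2(\pi)=0$.
\end{lemm}
\begin{proof}
We may assume that $\pi$ is irreducible and $x$ is a geometric point. By Lemma 2.5, $H^1(T_xj_!\pi)_b$ is the cokernel of $I_x\pi\ra\pi\otimes\La$. It has the form $\pi\otimes\La/J$ and is killed by the exact functor $I_x$. If it is non-zero, then $I_x\pi=0$ by d\'evissage. This condition makes sense over $\bar{\mb{F}}_q$, where $\Div^1$ has a single point, so it then holds for all $x$. Thus $\mc{W}(\pi)$ is supported at the origin and $N$ acts trivially on $\pi$, which is absurd.

It follows that the top cohomology sheaf of $T_xj_!\pi$ is $j_!\mc{S}^2(\pi)$, in degree $1$. The truncation map is adjoint to a map from $\pi$ to a twist of $R\Gamma_c(\Omega,\mc{S}^2(\pi))$. This complex lies in degrees $\geq1$. So the map is zero and $\mc{S}^2(\pi)=0$. Finally $\pi^{\SL_2(F)}=0$.
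\end{proof}

\subsection{Induced representations}

Put $K_m=1+p^{m+1}M_2(\mc{O}_F)$, $N_m=N\cap K_m$ and $\bar{N}_m=\bar{N}\cap K_m$. Let $\mf{n}_m$ be the maximal ideal of $\mb{F}_p[[K_m]]$. The graded ring is $\mb{F}_p[\bar{u},h,u]$, where the three sets of variables come from $\bar{N}$, the diagonal torus and $N$. We identify these rings for different $m$ by taking $p$-th powers of generators. By definition $\dim\pi$ is the dimension of the support of $\gr_{\mf{n}_0}\pi^\vee$.

In the next statement $N$ may act non-trivially on $X$.

\begin{prop}
Let $\pi$ be supersingular with $\dim\pi\leq d$. Then
$$\Hom_G(\Ind_B^GX,\pi)=0$$
for every smooth representation $X$ of $B$.
\end{prop}
\begin{proof}
We work over $\mb{F}_p$. Let $f$ be a homogeneous polynomial of degree $e$ which kills $\gr\pi^\vee$, and let $f_m\in\mb{F}_p[[K_m]]$ be its lift by ordered monomials. We claim that there is a power $A$ of $p$ with
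\begin{equation}
f_m^A\,\pi^\vee\subset\mf{n}_m^{eA+1}\pi^\vee\quad\text{for all }m.\tag{3.1}
\end{equation}
Indeed, $f_0$ raises the $\mf{n}_0$-adic degree on $\pi^\vee$ by at least $e+1$, and
$$f_m^p-f_{m+1}\in\mf{n}_m^{ep+1}\subset\mf{n}_0^{p^m(ep+1)}.$$
By induction $f_m$ raises the degree by at least $p^m(e+1/p)$. The ring $\mb{F}_p[[K_0]]$ is filtered free over $\mb{F}_p[[K_m]]$ on monomials of degree less than $4dp^m$. Hence $\mf{n}_0^{ap^m}\pi^\vee\subset\mf{n}_m^{a-4d}\pi^\vee$, and (3.1) holds once $A\geq p(4d+1)$.

Let $\Phi:\Ind_B^GX\ra\pi$ be non-zero. For $\phi\in C_c(\bar{N})$ and $v\in X$, write $[\phi,v]$ for the corresponding section on $\bar{N}\subset G/B$. The vectors $v$ with $\Phi[1_{\bar{N}_m},v]=0$ for all large $m$ form a subrepresentation, and $\Phi$ kills its induction. We divide by it. Then, for each $v\neq0$, we have $\Phi[1_{\bar{N}_m},v]\neq0$ for all large $m$. Put $t=\left(\begin{smallmatrix}p&0\\0&1\end{smallmatrix}\right)$.

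Let $X_0\subset X$ be a finite $N_0$-stable subspace, and let $p^c>eA$. Consider
$$Y_m=[\,C(\bar{N}_m/\bar{N}_{m+c}),\,t^mX_0\,].$$
For large $m$ this space is fixed by $K_{2m}\supset[K_m,K_m]$. So it is stable under $K_m$: the group $\bar{N}_m$ acts on the first factor, $N_m$ acts on the second, and the torus acts trivially. Its $\bar{N}_m$-invariants are the vectors $t^m[1_{\bar{N}_{2m}},v]$ with $v\in X_0$. Hence $\Phi$ is injective on $Y_m$ for large $m$. By (3.1), $f(\bar{u},0,u)^A$ kills
$$\gr Y_m^\vee=\mb{F}_p[\bar{u}]/(\bar{u}_1^{p^c},\dots,\bar{u}_d^{p^c})\otimes\gr X_0^\vee.$$
Write $f(\bar{u},0,u)=\sum\bar{u}^\alpha f_\alpha(u)$. Then each $f_\alpha^A$ kills $\gr X_0^\vee$.

As $f$ runs over generators of the annihilator, the $f_\alpha$ have no common zero $u\neq0$. Otherwise the support of $\gr\pi^\vee$ would contain a linear space of dimension $d+1$. So the Loewy length of $X_0$ is bounded independently of $X_0$. But if $N$ moves a vector $v$, then the Loewy length of $\mb{F}_p[N_0]t^av$ tends to infinity with $a$. Thus $N$ acts trivially on $X$.

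Now take $v\neq0$ fixed by $B\cap K_m$. The vectors $\Phi[1_{\bar{N}_m},t^av]$ lie in the finite space $\pi^{K_m}$ and are non-zero for large $a$. Each is the image of the next under the Hecke operator of $t^{-1}$. So the ordinary part of $\pi$ is non-zero, which is impossible for a supersingular representation by \cite[Theorem 4.4.6]{em}.
\end{proof}

By d\'evissage the proposition also holds with target $\pi\otimes\La(S)$, for any $\pi$ of finite length with constituents of this kind.

\section{$p$-adic Langlands correspondence and analytic cohomology}

In this section we construct the Galois parameter, show that it determines the representation, and prove the main theorems.

\subsection{The Galois parameter}

Let $\pi$ have finite length, a central character, and supersingular constituents of dimension at most $d$. Put $\mc{S}=\mc{S}^1(\pi)$ and
$$\mc{A}_{x,y}=j^*T_xT_yj_!\pi,\qquad\mc{A}_{x+y}=j^*T_{x+y}j_!\pi.$$
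By (2.1) and Lemma 3.3 there is a triangle
\begin{equation}
j^*T_xj_!\mc{S}_y\ra\mc{A}_{x,y}\ra\Ind_B^G\big((T_yj_!\pi)_b\big)[1]\tag{4.1}
\end{equation}
whose last term lies in degrees $\leq-1$. So the first map is surjective on $H^0$, and $\mc{A}_{x,y}$ and $\mc{A}_{x+y}$ lie in degrees $\leq1$. By Lemma 2.1, the counit $j^*T_xj_!\mc{S}_x\ra\delta_x\otimes\pi$ is surjective on $H^0$. In particular $\mc{S}^1$ is exact and faithful on such representations. Proposition 3.4 and adjunction give
\begin{equation}
\Hom_G(\mc{A}_{x,y},\pi)=\Hom_{D^\times}(\mc{S}_y,\delta_x^{-1}\otimes\mc{S}_x)\tag{4.2}
\end{equation}
over any strictly totally disconnected base. For $x=y$ the counit corresponds to the identity.

\begin{prop}
If $\pi$ is supersingular and non-abelian with $\dim\pi\leq d$, then $\mc{S}^1(\pi)=\rb_\pi\otimes\tau$, where $\rb_\pi:G_F\ra\GL_2(k)$ is absolutely irreducible with determinant $\delta$.
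\end{prop}
\begin{proof}
Take $s=1$. Let both legs vary over the $W_F$-cover $\mc{Y}=\Spd\mb{C}_p^\flat\times_{\bar{\mb{F}}_q}\Spd C$ of $\Div^1$, where the local systems are trivialised. By (4.2), an element $e\in\End_{D^\times}(\mc{S})$ gives a map $\mc{A}_{x,y}\ra\pi$. Off $\Delta$ we have $\mc{A}_{x,y}=\mc{A}_{x+y}=\mc{A}_{y,x}$. So $e$ corresponds there to a map $c(e):\mc{S}\ra\mc{S}\otimes\La$.

The construction commutes with the $|k|$-th power Frobenius of $\La$. Hence $c(e)$ has locally constant coefficients in $k$. The space $\mc{Y}$ is a limit of punctured discs, indexed by the finite extensions of $\bar{\mb{F}}_q((t))$, and their skeleta correspond bijectively. Each point of $\mc{Y}$ is joined to the skeleton by a path which meets no other $C$-point. So $\mc{Y}$ stays connected when $C$-points are removed. It follows that $c(e)$ is constant, and that $c$ is an involution of $\End_{D^\times}(\mc{S})$.

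The maps $e:\mc{A}_{x,y}\ra\pi$ and $c(e):\mc{A}_{y,x}\ra\pi$ agree on $\mc{A}_{x+y}$ off $\Delta$. We claim that they also agree for $y=x$. Fix a $C$-point $x$ of $\mc{Y}$ and geometric points $y_n\ra x$ off $\Delta$, with fields $C_n$. Let $S$ be the strictly totally disconnected space with $\mc{O}^+(S)=\prod\mc{O}_{C_n}$. Since $\pi$ is admissible, $\pi\otimes\La(S)$ is the $H^0$ of the derived product of the $\pi\otimes\La(C_n)$ in smooth representations. As $\mc{A}_{x+y}$ lies in degrees $\leq1$, a map from it to $\pi\otimes\La(S)$ which vanishes at each $y_n$ is zero. At a non-principal ultrafilter we have $y=x$, and the claim follows.

So for $y=x$ the map $e-c(e)$ factors through the counit. This means that
\begin{equation}
e-c(e)\ \text{comes from}\ \End_G(\pi\otimes\La).\tag{4.3}
\end{equation}
Let $a\mapsto\bar{a}$ be the anti-involution of $k[W_F]$ with $\bar{\gamma}=\delta(\gamma)\gamma^{-1}$. Equivariance of (4.2) in the leg $x$ gives $c(ae)=c(e)\bar{a}$. By (4.3), $c(1)$ is a scalar $u$, and $u^2=1$. Therefore $z(a)=a-u\bar{a}$ acts on $\mc{S}$ by a scalar for every $a$.

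Suppose that $u=1$. Then on $\mc{S}$ we have
$$z(aa')=[a,a']+z(a)a'+z(a')a-z(a)z(a').$$
Taking $a'=a$, we see that $z(a)=0$ whenever $a$ is not scalar. As $\pi$ is non-abelian, this gives $z=0$, and then all commutators vanish. This is a contradiction. So $u=-1$, and $a+\bar{a}$ and $a\bar{a}$ are scalars. The image of $k[W_F]$ is thus a Cayley-Hamilton $k$-algebra of degree two. Over $\bar{k}$ it has an irreducible module of dimension greater than one, so it is $M_2(k)$ (\cite[Theorems 2.12 and 2.22]{che}).
\end{proof}

Fix $\rb$, $\zeta$ and $R$ as in Theorem B. Let $\mc{C}$ be the category of smooth $\mc{O}[G]$-modules of finite length with central character $\zeta$, whose constituents are as in Proposition 4.1 with parameter $\rb$.

\begin{prop}
The ring $R$ acts naturally on the objects of $\mc{C}$, and $\mc{S}^1(\pi)=\rho^{univ}\otimes_R\tau$ for some $R[D^\times]$-module $\tau$.
\end{prop}
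\begin{proof}
We repeat the previous proof, with $s$ such that $\varpi^s\pi=0$. By d\'evissage, $G_F$ acts on $\mc{S}$ through a finite quotient. So Lemma 2.6 shows that $c(e)$ is constant, and (4.3) follows as before. Now $c(1)$ comes from an involution $u$ of $\pi\otimes\La$ which is natural in $\pi$. It is $-1$ on the constituents, hence $u=-1$.

Thus $a+\bar{a}$ comes from a natural endomorphism of $\pi\otimes\La$. By faithfulness of $\mc{S}^1$, this endomorphism is defined over $\mc{O}$. We obtain a pseudo-character with determinant $\delta$ which lifts that of $\rb$, and $\mc{S}$ satisfies its Cayley-Hamilton identity. We conclude by \cite[Theorem 2.22]{che}.
\end{proof}

\subsection{Cohomology with compact support}

In this subsection and the next, $s=1$ and $\pi\in\mc{C}$ is killed by the maximal ideal $\mf{m}_R$. Thus $\mc{S}^1(\pi)=V\otimes\tau$, where $V$ is the space of $\rb$. Put
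$$\mc{P}_x=j^*T_xj_!\tau=R\Gamma_c(\Omega,\tau)[1],\qquad\mc{P}_x^*=j^*T_xj_*\tau=R\Gamma(\Omega,\tau)[1].$$
Since $V^\vee\otimes\delta=V$, the counit gives a map $\epsilon_x:\mc{P}_x\ra V_x\otimes\pi$. The object $\mc{P}_x^*$ is not discrete, and over a base $S$ it is always formed using $j_*$ over $S$. We write $h^n=\varinjlim_KH^n(K,-)$ for derived smooth vectors. On discrete objects $h^n=H^n$.

\begin{prop}
Let $x$ be a geometric point.
\begin{enumerate}
\item $\mc{P}_x$ lies in degree $0$, and $\epsilon_x$ is surjective.
\item $h^n\mc{P}_x^*=0$ for $n<0$.
\item The map $\ker\epsilon_x\ra\mc{P}_x^*$ is zero.
\end{enumerate}
\end{prop}
\begin{proof}
We keep $x$ fixed and let a second leg $y$ vary over strictly totally disconnected spaces $S$.

(1) Let $Q_x=H^1\mc{P}_x$. By (4.1) and Lemma 2.1, $H^1\mc{A}_{x+y}=H^1\mc{A}_{x,y}=V_y\otimes Q_x$. So we get isomorphisms
$$c:V_y\otimes Q_x\simeq V_x\otimes Q_y,$$
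functorial in $(S,y)$ and equal to the identity for $y=x$. Let $a\in Q_x$, and let $e\in\End(V_x)$ be non-scalar. The formula
\begin{equation}
v\mapsto c^{-1}(e\otimes1)c(v\otimes a)\tag{4.4}
\end{equation}
defines a section of $\End(V)\otimes Q_x$ over $\Div^1$. By Lemma 2.6 and Schur's lemma, it has the form $1\otimes a'$. Its value at $y=x$ is $e\otimes a$. Hence $a=0$, and $\mc{P}_x$ lies in degree $0$.

For surjectivity we may now assume $\pi$ irreducible. The cokernel of $\epsilon_x$ is $Q\otimes\pi$ for a quotient $Q$ of $V_x\otimes\La$. The zero map $\mc{P}_x\ra Q\otimes\pi$ is adjoint to the map $\tau\ra Q\otimes V_x^\vee\otimes\tau$ given by this quotient. So $Q=0$.

(2) Define $\mc{A}^*_{x,y}$ and $\mc{A}^*_{x+y}$ using $j_*\pi$ in place of $j_!\pi$. We claim that
\begin{equation}
h^n\mc{A}^*_{x,y}\ra V_y\otimes h^n\mc{P}_x^*\tag{4.5}
\end{equation}
is bijective for $n<0$ and injective for $n=0$. Let $Y=\La[G/K]$. By adjunction and (2.1), the fibre of the map on $R\Gamma(K,-)$ is, up to a twist,
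$$R\Hom_G\big(\Ind_B^G((T_xj_!Y)_b)[1],\pi\big).$$
The first argument lies in degrees $\leq0$, and its $H^0$ is induced. By Proposition 3.4 the fibre lies in degrees $\geq1$, as claimed.

By Lemma 2.1 we get $h^{-1}\mc{A}^*_{x+y}=V_y\otimes h^{-1}\mc{P}_x^*$, so again we have a symmetry $c$. For fixed $K$, the functor
$$S\mapsto R\Gamma(K,\mc{P}^*_{x,S})=R\Hom_{D^\times}(j^*Z_x^{-1}T_xj_!Y,\ \tau\otimes\La(S))$$
is a v-sheaf of complexes. By Lemma 2.6, its cohomology on $\Div^1$ with coefficients in $\End(V)$ is $R\Gamma(G_F,\End V)\otimes R\Gamma(K,\mc{P}_x^*)$. In the lowest degree, global sections therefore have the form $1\otimes a'$. This remains true after the limit over $K$, as $\Div^1$ is quasi-compact and quasi-separated. So the argument with (4.4) shows that $h^{-1}\mc{P}_x^*=0$. The displayed formula, tested at geometric points, gives the same vanishing over every $S$.

(3) Let $\mc{I}_x(S)$ be the image of $H^0\mc{P}_{x,S}$ in $h^0\mc{P}^*_{x,S}$. By (4.1) and (4.5), the image of $H^0\mc{A}_{x,y}$ in $h^0\mc{A}^*_{x,y}$ is $V_y\otimes\mc{I}_x(S)$. By Lemma 2.1, the image of $H^0\mc{A}_{x+y}$ in $h^0\mc{A}^*_{x+y}$ is
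$$\ker\big(V_y\otimes\mc{I}_x(S)\ra\delta_x\otimes\pi\otimes\La(\Delta_S)\big).$$
This kernel is therefore symmetric in $x$ and $y$, by an isomorphism $c$.

Let $a\in\mc{I}_x$ come from $\ker\epsilon_x$. Then $v\otimes a$ lies in the kernel for every $v$. The element $(e\otimes1)c(v\otimes a)$ lies in the corresponding kernel too, because its restriction to $\Delta_S$ is $ev\otimes a$. So (4.4) is defined. By (2), the lowest degree is now $0$, and we conclude as before that $a=0$. Finally, by (2), a map from a smooth representation to $\mc{P}_x^*$ is determined by its effect on $h^0$.
\end{proof}

\begin{prop}
There is a discrete sheaf $\mc{F}$ on the odd components of $\Bun$, with central character, such that $j^*\mc{F}=\tau$ and
$$j^*T_x\mc{F}\simeq V_x\otimes\pi$$
over $\Div^1$.
\end{prop}
\begin{proof}
Call an \emph{extension} a discrete object $\mc{F}'$ with $j^*\mc{F}'=\tau$, such that $i^*\mc{F}'$ is supported at $b$ and lies in degrees $\leq0$. Put $X'=H^0\mc{F}'_b$. For a geometric point $x$, formula (2.1) gives a boundary map
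$$\beta_x:\Ind_B^GX'\ra\mc{P}_x.$$
By Proposition 3.4 its image lies in $\ker\epsilon_x$. We need three more facts.

(a) \emph{For a given $x$, there is an extension with $\mathrm{im}\,\beta_x=\ker\epsilon_x$.} Let $Y=\ker\epsilon_x$. The inclusion $Y\subset\mc{P}_x$ is adjoint to a map $\mc{G}=Z_x^{-1}T_xj_!Y\ra j_!\tau$. This vanishes on the stable locus by Proposition 4.3(3), so it factors through $i_*i^*\mc{G}$, which lies in degrees $\leq1$. Take for $\mc{F}'$ the cone of $i_*i^*\mc{G}\ra j_!\tau$.

(b) \emph{The kernel of $\beta_x$ is $\Ind_B^GX^0$ for some $X^0\subset X'$.} Pull $\mc{F}'$ back to $\mb{P}^1=\Omega\cup\mb{P}^1(F)$. Its negative cohomology sheaves are supported on a profinite set, so $\ker\beta_x=\Gamma(\mb{P}^1,\mc{H}^0\mc{F}')$. Such a section is a smooth vector, so it vanishes on $\Omega$ by Proposition 4.3(2). Thus $\ker\beta_x$ consists of the sections supported on $\mb{P}^1(F)$. It is a module over the locally constant functions on $\mb{P}^1(F)$, hence induced.

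(c) \emph{The submodule $X^0$ does not depend on $x$.} Restrict $\beta_x$ to $C_c(N)\otimes X'$ and apply the left exact functor $H^0\mc{W}(-)(\dd)$, with $\deg\dd=d$. We find that $X^0$ is the kernel of the boundary map
$$X'\ra H^0\mc{W}(j_!\tau)(\dd+x)$$
at the origin of $\Bun_N(\dd+x)$. This map depends only on $\dd+x$. As $d+1\geq2$, we can choose this divisor to contain any two given legs.

Fix $x$ and take $\mc{F}'$ as in (a). Let $x'$ be another leg, over an extension of $C$, and let $\mc{F}''$ be as in (a) for $x'$. Apply (b) and (c) to the sum of $\mc{F}'$ and $\mc{F}''$ amalgamated along $j_!\tau$. Looking at the leg $x$, we see that $X'$ surjects onto $(X'\oplus X'')/X^0$. Looking at $x'$, we deduce that $\mc{F}'$ satisfies (a) for $x'$ as well.

Every geometric point of $\mathrm{Aut}(b)$ lies in the copy of $B$ attached to some leg. So $X^0$ is stable under $\mathrm{Aut}(b)$ by (c). By the proof of (b), the sheaf $i_*X^0$ lifts to $\mc{H}^0\mc{F}'$ over the v-cover $\mb{P}^1$. A lift is unique, so it descends. Put $\mc{F}=\mc{H}^0\mc{F}'/i_*X^0$ and $X=X'/X^0$. Then
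\begin{equation}
0\ra\Ind_B^GX\ra H^1_c(\Omega,\tau\otimes\La)\ra V_x\otimes\pi\otimes\La\ra0\tag{4.6}
\end{equation}
is exact at each geometric point of $\Div^1$. This is the required isomorphism. The centre acts by $\zeta$ on $\tau$ and on $X$. It then acts by $\zeta$ on $\mc{F}$, as there is no non-zero map $i_*X\ra j_!\tau$.
\end{proof}

\subsection{Uniqueness}

Fix distinct $C$-points $y_1,\dots,y_d$ of $\Div^1$, with complement $U$, and put $I=I_{y_1}\cdots I_{y_d}$. We use the notation of Lemma 2.7 and the following remark. Let $\mc{K}$ be the extension by zero of an \'etale locally constant $\La$-module on $\sigma(U^{[d]})$. Since $\widehat{N}$ is perfectoid of dimension $d$, the complex $\mc{W}^{-1}\mc{K}$ lies in degrees $\leq0$. By Lemmas 2.2 and 2.7,
\begin{equation}
\text{a map }\mc{K}\ra\mc{K}_M\text{ is zero if it is zero on }H^0\mc{W}^{-1}.\tag{4.7}
\end{equation}

\begin{prop}
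There is an exact functor $\pi\mapsto M(\pi)$ to flat $\La$-modules, with $M(\pi)\neq0$ for $\pi\neq0$, and a functorial $\mf{S}_d$-equivariant isomorphism
$$\theta:\sigma^*\mc{W}(\pi)\simeq V^{\boxtimes d}\otimes M(\pi)$$
over $U^{[d]}$, where $\mf{S}_d$ acts trivially on $M(\pi)$. It extends to a morphism over $U^d$.
\end{prop}
\begin{proof}
For $\deg\dd=d$, Propositions 2.4 and 4.4 give a triangle
\begin{equation}
\mc{W}(\mc{F})(\dd+x)\ra V_x\otimes\mc{W}(\pi)(\dd)\ra\delta_x\otimes\mc{W}(\mc{F})(\dd-x).\tag{4.8}
\end{equation}
Let $(x_l)\in U^d$ and put $\dd_l=y_1+\dots+y_{l-1}+x_l+\dots+x_d$. We have maps
$$V_{y_l}\otimes\mc{W}(\pi)(\dd_l)\xleftarrow{\ \sim\ }\mc{W}(\mc{F})(\dd_l+y_l)\ra V_{x_l}\otimes\mc{W}(\pi)(\dd_{l+1}).$$
Put $W_0=\mc{W}(\pi)(y_1+\dots+y_d)$. Composing these maps, we obtain
\begin{equation}
V_{y_1}\otimes\dots\otimes V_{y_d}\otimes\sigma^*\mc{W}(\pi)\ra V^{\boxtimes d}\otimes W_0\tag{4.9}
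\end{equation}
over $U^d$, and this is an isomorphism over $U^{[d]}$.

\medskip

We first show that $W_0\neq0$ if $\pi\neq0$. Let $\dd'$ have degree $d-1$ and let $z\not\leq\dd'$. By Lemma 2.1 and Proposition 2.4, $\mc{W}(\mc{F})(\dd')$ is a direct summand of
$$\mc{W}(T_zT_z\mc{F})(\dd')=V_z\otimes\mc{W}(\pi)(\dd'+z).$$
Since $N$ acts non-trivially on $\pi$, there is a geometric point $\dd$ with $\mc{W}(\pi)(\dd)\neq0$. Choose one with the largest number of distinct points. Suppose that $2x\leq\dd$, and take distinct points $y,z$ outside $\dd$. Then $\mc{W}(\mc{F})(\dd+y)\neq0$. By (4.8) at $\dd-x+y$, either $\mc{W}(\pi)(\dd-x+y)\neq0$ or $\mc{W}(\mc{F})(\dd-2x+y)\neq0$. In the second case $\mc{W}(\pi)(\dd-2x+y+z)\neq0$. Both cases contradict maximality. So $\dd$ is multiplicity free. Exchanging its points one at a time by (4.8), we get $W_0\neq0$.

\medskip

The complex $W_0$ has Tor-amplitude $[0,d]$. Let $n$ be its top degree, and let $\mc{K}$ be the pushforward of $V^{\boxtimes d}$ from $U^{[d]}$, extended by zero. A non-zero class in $H^nW_0$ and (4.9) give maps
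$$\mc{K}[-n]\ra\mc{W}(I\pi)^{\oplus2^d}\ra\mc{K}_{H^nW_0}[-n]$$
with non-zero composite. By (4.7), $H^n(I\pi)\neq0$. As $I$ is exact, $n=0$. So $W_0$ is a flat module.

Over $U^{[d]}$, the sheaf $\sigma^*\mc{W}(\pi)$ is a direct summand of $V^{\boxtimes d}\otimes W_0$. By Lemma 2.6 it equals $V^{\boxtimes d}\otimes M(\pi)$ for a direct summand $M(\pi)$ of $W_0$. The same lemma shows that $M(\pi)$ is functorial and exact in $\pi$, and that the descent datum along $\sigma$ is given by an action of $\mf{S}_d$ on $M(\pi)$. The map (4.9) provides the extension to $U^d$.

\medskip

It remains to show that a transposition acts trivially when $d\geq2$. Fix a multiplicity free divisor $\dd'=\dd''+z$ of degree $d-1$ in $U$, and let $x_1,x_2$ vary in $U\setminus\dd'$. By (4.8) with $x=x_1$ and with $x=x_2$ we have two maps
$$a_1,a_2:H^0\mc{W}(\mc{F})(\dd'+x_1+x_2)\ra V_{x_1}\otimes V_{x_2}\otimes M',$$
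with $M'$ constant. They are exchanged by the symmetry of $x_1$ and $x_2$. Off the diagonal both are isomorphisms, so $a_2=(1\otimes c)a_1$ with $c\in\mathrm{Aut}(M')$, by Lemma 2.6. The identity extends to the diagonal. To see this, use a space $S$ as in the proof of Proposition 4.1: a class at a point of $S$ lifts to $S$, and a section of $M'\otimes\La$ which vanishes on a dense set is zero.

On the diagonal, $a_2$ is $a_1$ followed by the flip of $V\otimes V$. By (4.8) the image of $a_1$ there is the kernel of a map
$$V\otimes V\otimes M'\ra\delta\otimes H^0\mc{W}(\mc{F})(\dd').$$
This kernel contains $\mathrm{Sym}^2V\otimes M'$ by Lemma 2.6, since $\Hom_{G_F}(\mathrm{Sym}^2V,\delta)=0$. Hence $c=1$. Finally, (4.8) with $x=z$ identifies the source of $a_1$ with $V_z\otimes\mc{W}(\pi)(\dd''+x_1+x_2)$ off the diagonal, symmetrically in $x_1$ and $x_2$. So the transposition acts trivially on $M(\pi)$.
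\end{proof}

We can now prove the main local result.

\begin{theo}
The category $\mc{C}$ has at most one simple object, and every object killed by $\mf{m}_R$ is semisimple.
\end{theo}
\begin{proof}
Let $\pi$ be killed by $\mf{m}_R$, and let $M'\subset M(\pi)$ be a submodule. By Proposition 4.5, $V^{\boxtimes d}\otimes M'$ descends to $\sigma(U^{[d]})$, and its extension by zero $\mc{K}'$ maps to $\mc{W}(\pi)$. Let $Y(M')$ be the image of $H^0\mc{W}^{-1}\mc{K}'$ in $\pi\otimes\La$. It is stable under $P$, and its formation commutes with images under $G$-maps. We claim that
\begin{equation}
Y(M')\subset Y(M'')\quad\Longrightarrow\quad M'\subset M''.\tag{4.10}
\end{equation}
Indeed, $I$ is exact and does not change $\mc{W}^{-1}\mc{K}'$. So $IY(M')$ is the image of $H^0\mc{W}^{-1}\mc{K}'$ in $I\pi$. The extension of $\theta$ gives a map
$$I\pi\ra H^0\mc{W}^{-1}\mc{K}_{M(\pi)/M''}$$
which kills $IY(M'')$, hence $IY(M')$. By (4.7) the map $\mc{K}'\ra\mc{K}_{M(\pi)/M''}$ is zero. This proves (4.10).

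Suppose that $\pi_1$ and $\pi_2$ are non-isomorphic simple objects. Take $\pi=\pi_1\oplus\pi_2$ and non-zero elements $w_l\in M(\pi_l)$. By Theorem 3.1, every $P$-stable submodule of $\pi\otimes\La$ is the sum of its two projections. By (4.10), the cyclic module $\La(w_1,w_2)$ contains $\La w_1\oplus\La w_2$. This is impossible, because the submodules of a cyclic $\mc{O}_C$-module are totally ordered.

Suppose now that $\pi$ is a non-split extension of a simple object $\pi_1$ by itself. Let $\nu$ be the composite $\pi\ra\pi_1\ra\pi$. We claim that every $P$-stable submodule $Y\subset\pi\otimes\La$ is stable under $\nu$. Write $\pi_1\otimes J$ for its image in the quotient and $\pi_1\otimes J'$ for its intersection with the subobject. If $a\in J\setminus J'$, choose a $k$-linear form $\lambda$ on $\La$ with $\lambda(J')=0$ and $\lambda(a)=1$. Then $1\otimes\lambda:Y\ra\pi$ factors through $\pi_1\otimes J$, and its restriction to $\pi_1\otimes a$ splits the extension over $P$. This contradicts Theorem 3.1, so $J\subset J'$ as claimed.

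By (4.10), $\nu w\in\La w$ for all $w\in M(\pi)$. The image of $\nu$ is $M(\pi_1)$, which is flat and non-zero. So we can choose $w$ with $\varpi^{1/2}\nu w\neq0$. Then
$$\nu w\in\La w\cap\ker\nu\subset\varpi^{1/2}\La w,$$
and the last module is killed by $\varpi^{1/2}$. This is a contradiction.
\end{proof}

\subsection{Existence and deformations}

\begin{lemm}
Let $\Pi$ be an admissible smooth $\mc{O}/\varpi^s[G]$-module with $\mc{S}^0(\Pi)=0$, such that all irreducible Galois subquotients of $\mc{S}^1(\Pi)$ are isomorphic to $\rb$. Then every absolutely irreducible $\pi\subset\Pi$ with $\dim\pi\leq d$ is supersingular and non-abelian, with parameter $\rb$.
\end{lemm}
\begin{proof}
As $\mc{S}^0(\Pi)=0$, the representation $\pi$ is not a character. If it is not supersingular, then $\mc{S}^1(\pi)\ra\mc{S}^1(\Pi)$ is zero by Lemma 3.2. So $\mc{S}^1(\pi)$ is a quotient of $\mc{S}^0(\Pi/\pi)$ and $D^1$ acts trivially on it, against the same lemma.

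Hence $\pi$ is supersingular. The counit for $\pi$ is surjective on $H^0$, so its composite with $\pi\ra\Pi$ is non-zero. By adjunction, and since $\mc{S}^0(\Pi)=0$, the map $\mc{S}^1(\pi)\ra\mc{S}^1(\Pi)$ is non-zero. Now apply Proposition 4.1.
\end{proof}

We pass to the global setting. Let $L$ be a totally real field with a place $\mf{p}$ such that $L_{\mf{p}}=F$. Take a totally definite quaternion algebra over $L$ which is split at $\mf{p}$. Fix a sufficiently small level $U^{\mf{p}}$ and a central character of finite order, with component $\zeta$ at $\mf{p}$. Let
$$\Pi=\varinjlim_KS(U^{\mf{p}}K,E/\mc{O})_{\mf{m}}$$
be the space of automorphic forms, localised at a maximal ideal $\mf{m}$ of the Hecke algebra $\mb{T}$. We normalise the associated Galois representations $r$ and $\bar{r}$ as in \cite{sch}, and assume that $\bar{r}|_{G_F}=\rb$. We use the following results.
\begin{itemize}
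\item $\mc{S}^0(\Pi)=0$, and $\mc{S}^1(\Pi)$ has the form $r\otimes_{\mb{T}}(-)$ (\cite[Theorems 5.8 and 6.2]{sch}).
\item The Hecke eigenspaces in the corresponding Banach space have an infinitesimal character (\cite[Theorems 9.20 and 9.24]{dps1}).
\item For $p>2$, an admissible Banach representation of $G$ with an infinitesimal character has dimension at most $d$ (\cite{sor}).
\end{itemize}

\begin{theo}
The representation $\Pi$ is a union of objects of $\mc{C}$, on which $R$ acts through the map $R\ra\mb{T}_{\mf{m}}$ given by $r|_{G_F}$. In particular $\Pi[\mf{m}]$ is a direct sum of copies of the simple object of $\mc{C}$.
\end{theo}
\begin{proof}
Each vector of $\Pi$ lifts to a classical form with coefficients in $E$. After extending scalars, this is a finite sum of eigenforms. So the subrepresentation $\Pi_1$ generated by the vector has dimension at most $d$. It lies in $\Pi'=\Pi[\mf{m}^a]$ for some $a$. The quotient $\Pi/\Pi'$ embeds in a product of copies of $\Pi$, so it has no $\SL_2(F)$-invariants. Hence $\mc{S}^1(\Pi')\subset\mc{S}^1(\Pi)$.

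By faithfulness of $\mc{S}^1$, the two actions of $R$ agree on any subobject of $\Pi'$ lying in $\mc{C}$. By Theorem 4.6 and admissibility, such subobjects have bounded length. Let $\Pi_0$ be the largest one contained in $\Pi_1$. The group $\mc{S}^0(\Pi'/\Pi_0)$ has abelian Galois action and embeds in $\mc{S}^1(\Pi_0)$, so it vanishes. Also $\mc{S}^2(\Pi_0)=0$. Thus Lemma 4.7 applies to $\Pi'/\Pi_0$.

If $\Pi_1\neq\Pi_0$, then over a finite extension of $k$ the quotient contains a representation as in Proposition 4.1 with parameter $\rb$. By Theorem 4.6 this representation is isomorphic to its Galois conjugates, so it descends to $k$. This contradicts the maximality of $\Pi_0$. The last assertion follows from Theorem 4.6.
\end{proof}

\begin{proof}[Proof of Theorem A]
The first part is Lemma 3.2 and Proposition 4.1. The parameter determines the central character, so injectivity is Theorem 4.6. By \cite[Corollary A.3]{gk}, an unramified twist of any $\rb$ is the restriction of a modular $\bar{r}$ which satisfies the Taylor-Wiles hypotheses. The functor $\mc{S}^1$ is compatible with twists. So Theorem 4.8 gives a representation with parameter $\rb$ over a finite extension of $k$, and it descends to $k$ as above.
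\end{proof}

\begin{proof}[Proof of Theorem B]
The category in question is $\mc{C}$. It has one simple object, whose endomorphism ring is $k$. By Gabriel's theorem it is the category of finite length modules over a local pseudo-compact ring $R'$ with residue field $k$. Proposition 4.2 gives a map from $R$ to the centre of $R'$. By Theorem 4.6 we have $R'/\mf{m}_RR'=k$. Hence $R'=R/\mf{a}$ for an ideal $\mf{a}$, and we must show that $\mf{a}=0$.

We may extend scalars and twist. As $p$ is odd, we may therefore place ourselves in the global setting of the previous proof. We apply the standard patching construction (\cite{ceg}; see \cite{dps2} for quaternion algebras). It gives a flat local $R$-algebra $R_\infty$, a power series ring $S_\infty\ra R_\infty$ with $\dim R_\infty=\dim S_\infty+2d$, and a non-zero $R_\infty[G]$-module $M_\infty$. This module is finite free over $S_\infty[[K/(K\cap F^\times)]]$ for small $K$, and its special fibre is $\Pi[\mf{m}]^\vee$.

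By Theorem 4.8 at the Taylor-Wiles levels, $\mf{a}$ kills $M_\infty$, and the special fibre has dimension at most $d$. The fibre dimension inequality (\cite[Appendix A]{gn}) gives
$$\dim S_\infty+3d\leq\dim R_\infty/\mf{a}R_\infty+d.$$
Thus $\dim R/\mf{a}=\dim R$. The ring $R$ is a domain by \cite{bip}, so $\mf{a}=0$.

Finally, a unit ball reducing to $\pi(\rb)$ has a central character, because $\End_G(\pi(\rb))=k$. Its reductions modulo $\varpi^s$ correspond to compatible $R$-modules which are free of rank one over $\mc{O}/\varpi^s$. Such a system is the same as a point $R\ra\mc{O}$.
\end{proof}

\subsection{Final remarks}

The sequence (4.6) realises $\rb\otimes\pi(\rb)$ in the cohomology of the tower with coefficients in the structure sheaf, in the spirit of \cite[Section 4.4]{cho}. We needed compact supports and the sheaf $\mc{O}^+/\varpi$, so this is not the statement conjectured there.

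\medskip

Our results do not cover $p=2$, nor the supersingular representations with abelian cohomology, which should belong to reducible Galois representations. Irreducibility is used in (4.4), in Lemma 2.7 and in Proposition 4.5. For the same reason, Theorem B says nothing about irreducible $\rho$ with reducible reduction.

\medskip

The characterisation of $\pi(\rb)$ and $B(\rho)$ is local, but our proof of their existence is global. It would be interesting to construct the sheaf $\mc{F}$ directly from the symmetric powers of $\rb$, as Drinfeld does over function fields.

\end{document}
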